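\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator\Leb{Leb}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\diam{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{op}[theorem]{Open problem}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}
\title{The erased loops in three-dimensional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be the scaling limit of loop-erased random walk in the unit ball of $\mathbb{R}^3$, and let $\mathcal{L}$ be an independent Brownian loop soup of intensity $1$. Travel along $\gamma$, and go once around each loop of $\mathcal{L}$ when it is first met, letting time pass only on the loops. We prove that this produces a continuous path, which is a standard Brownian motion stopped on the unit sphere. Moreover, this path and $\gamma$ are the joint scaling limit of simple random walk and its loop-erasure. The planar statement was conjectured by Lawler and Werner, and proved by Berestycki and Sauzedde, who posed the three-dimensional case as an open problem.
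\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Main results and motivation}
\label{s11}
We consider the problem of building a Brownian path in $\mathbb{R}^3$ from a simple curve and an independent Poisson collection of loops. Let $\mathcal{C}$ be the space of continuous paths $w:[0,T(w)] \to \mathbb{R}^3$ of finite duration $T(w)$, with the metric
\[
\rho(w,w'):=|T(w)-T(w')|+\sup_{t \geq 0}\big|w(t \wedge T(w))-w'(t \wedge T(w'))\big|.
\]
The same symbol is used for a path and for its range. Let $U$ be the open unit ball, and for $n \geq 1$ put
\[
\delta:=2^{-n}, \qquad h:=\delta^2/3, \qquad U_n:=U \cap \delta\mathbb{Z}^3.
\]
Let $S^n \in \mathcal{C}$ be the simple random walk on $\delta \mathbb{Z}^3$, started at $0$ and stopped at its first vertex outside $U$, where each edge is crossed at constant speed in time $h$. By Donsker's theorem, $S^n$ converges in distribution to a standard Brownian motion stopped on $\partial U$.

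Erasing the loops of $S^n$ in the order in which they appear leaves a simple polygonal curve $\gamma^n$, the {\em loop-erased random walk}. These curves converge in distribution to a random simple curve $\gamma:[0,1] \to \overline{U}$, see Theorem \ref{known} below.

Write $\mathbb{Q}^t_x$ for the distribution of the Brownian bridge from $x$ to $x$ of duration $t$. The {\em Brownian loop measure} in $U$ is
\begin{equation}
\label{mu}
\mu(d\ell):=1(\ell \subset U)\int_{\mathbb{R}^3}\int_0^{\infty}\mathbb{Q}^t_x(d\ell)\,\frac{dt\,dx}{t\,(2\pi t)^{3/2}}.
\end{equation}
Let $\mathcal{L}$ be a {\em Brownian loop soup}; that is, a Poisson point process with intensity $\mu$. We take $\mathcal{L}$ independent of $\gamma$, and let $\mathcal{L}_\gamma$ be the set of its loops which meet $\gamma$. Define
\begin{equation}
\label{clock}
\sigma(\ell):=\min\{s;~\gamma(s) \in \ell\} \quad \mbox{for}~\ell \in \mathcal{L}_\gamma,
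\qquad
A(s):=\sum_{\ell \in \mathcal{L}_\gamma,~\sigma(\ell) \leq s}T(\ell) \quad \mbox{for}~0 \leq s \leq 1,
\end{equation}
with $A(0-):=0$. We call $\sigma(\ell)$ the {\em position} of $\ell$, and $A$ the {\em clock}. The purpose of this paper is to prove the following theorem.

\begin{theorem}
\label{main}
\leavevmode
\begin{enumerate}
\item
Almost surely, the positions of the loops of $\mathcal{L}_\gamma$ are distinct, and each $\ell \in \mathcal{L}_\gamma$ visits the point $\gamma(\sigma(\ell))$ at exactly one time in $[0,T(\ell))$. Let $\ell^{\circ}$ be the cyclic shift of $\ell$ which starts at this time.
\item
Almost surely, the clock $A$ is finite and strictly increasing.
\item
Define a path $W$ on $[0,A(1)]$ by
\begin{equation}
\label{W}
\begin{aligned}
W(A(s))&:=\gamma(s) && \mbox{for}~0 \leq s \leq 1,\\
W(A(\sigma(\ell)-)+t)&:=\ell^{\circ}(t) && \mbox{for}~\ell \in \mathcal{L}_\gamma~\mbox{and}~0 \leq t \leq T(\ell).
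\end{aligned}
\end{equation}
Then $W$ is a standard three-dimensional Brownian motion started at $0$ and stopped on $\partial U$.
\item
The pair $(S^n,\gamma^n)$ converges in distribution to $(W,\gamma)$, where the first coordinate carries the metric $\rho$, and the second the uniform distance modulo reparametrization.
\end{enumerate}
\end{theorem}

By $(1)$ and $(2)$, the intervals $[A(s-),A(s)]$ for $0 \leq s \leq 1$ form a partition of $[0,A(1)]$, and each of them is either a point or the time interval of a single loop. So \eqref{W} makes sense. Note that $W$ does not depend on how $\gamma$ is parametrized.

Theorem \ref{main} is the continuum form of an exact identity for random walks, which we recall in Proposition \ref{discrete}. Lawler and Werner \cite{LW} conjectured such a statement in the plane, where $\gamma$ is an SLE$_2$ curve, and Berestycki and Sauzedde \cite{BS} recently proved their conjecture. The extension to three dimensions is posed as an open problem in \cite[Section 7]{BS}. As observed there, the planar proof rests on a deterministic continuity property of the operation \eqref{W}, and this property is lost in space.

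\begin{example}
\label{ex}
Take $\gamma(s)=(s,0,0)$, and let $\ell$ be the horizontal circle with center $(\frac12,0,0)$ and radius $\frac14$. It meets $\gamma$ at $\gamma(\frac14)$ and $\gamma(\frac34)$, so its position is $\frac14$. Both contacts survive every small deformation within the horizontal plane. But an arbitrarily small vertical translation removes both of them, and an arbitrarily small rotation about the tangent to $\ell$ at $\gamma(\frac34)$ moves the position to $\frac34$.
\end{example}

Our proof starts from the following published results about $\gamma^n$ and $\gamma$. Under $\mathbb{P}_x$, let $(X_k;~k \geq 0)$ be a simple random walk on $\delta\mathbb{Z}^3$ started at $x$. For $0<\epsilon<1$, regard $\gamma^n$ as a fixed set and put
\begin{equation}
\label{q}
q_n(\epsilon):=\max_{x \in U_n,~\dist(x,\gamma^n) \leq \epsilon^2}\mathbb{P}_x\big(X~\mbox{reaches distance}~\sqrt{\epsilon}~\mbox{from}~x~\mbox{before it visits}~\gamma^n\big).
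\end{equation}

\begin{theorem}
\label{known}
\cite{Kozma,LS,SS,Sh19}
\begin{enumerate}
\item
As $n \to \infty$, the curve $\gamma^n$ converges in distribution, for the uniform distance modulo reparametrization, to a random simple curve $\gamma$ from $0$ to $\partial U$.
\item
There are constants $\eta>0$ and $C<\infty$ such that $\mathbb{P}(q_n(\epsilon)>\epsilon^{\eta}) \leq C\epsilon$ for all $n$ and $\epsilon$.
\item
Almost surely $\dim_H\gamma=\beta$, where $\beta \in (1,\frac53]$ is the growth exponent of loop-erased random walk on $\mathbb{Z}^3$.
\end{enumerate}
\end{theorem}

In part $(1)$, convergence of the range is due to Kozma \cite{Kozma}, the absence of loops in the limit to Sapozhnikov and Shiraishi \cite{SS}, and convergence as curves, even in the natural parametrization, to Li and Shiraishi \cite{LS}. Part $(2)$ is the Beurling-type estimate of \cite[Theorem 3.1]{SS}. We only use its consequence
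\begin{equation}
\label{hit}
\lim_{\epsilon \to 0}\limsup_{n \to \infty}\mathbb{E}\,q_n(\epsilon)=0.
\end{equation}
Part $(3)$ is due to Shiraishi \cite{Sh18,Sh19}, and the bounds on $\beta$ to Lawler \cite{Lawler99}. For Theorem \ref{main} we need only the inequality $\dim_H\gamma \leq \frac53$, which is already in \cite{SS}.

Sapozhnikov and Shiraishi \cite{SS} proved that the union of $\gamma$ and the loops of $\mathcal{L}_\gamma$ is distributed as the range of Brownian motion. Theorem \ref{main} also identifies the order in which this set is traversed, and the time that is spent in each part of it. Here are three consequences which depend on this additional information.

\begin{corollary}
\label{cor}
\leavevmode
\begin{enumerate}
\item
Almost surely, for every $s \in [0,1]$, the last visit of $W$ to $\gamma([0,s])$ takes place at time $A(s)$, and at the point $\gamma(s)$.
\item
Let $E$ be the closed set of times left in $[0,A(1)]$ after removing the open time intervals of all the loops of $\mathcal{L}_\gamma$. Then $\dim_H E=\frac{\beta}{2}$ a.s.
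\item
The sum of the occupation measures of the loops of $\mathcal{L}_\gamma$ is distributed as the occupation measure of Brownian motion stopped on $\partial U$. In particular,
\begin{equation}
\label{laplace}
\mathbb{E}\exp\left(-\int_{\{\ell \cap \gamma \neq \emptyset\}}\big(1-e^{-\lambda T(\ell)}\big)\,\mu(d\ell)\right)=\frac{\sqrt{2\lambda}}{\sinh\sqrt{2\lambda}} \quad \mbox{for}~\lambda>0.
\end{equation}
\end{enumerate}
\end{corollary}

Like \cite{BS} and \cite{SS}, we pass to the limit in the random walk identity, treating long and short loops separately. For a long loop, we have to show that the behavior in Example \ref{ex} is unlikely along the lattice approximation. The idea of using \eqref{hit} to turn a close approach into a contact comes from \cite{SS}, where it decides whether a loop is attached. We apply it in each of a fixed number of time blocks of the loop. This recovers the whole set of contact times in the limit, and with it the position and the starting time.

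For the short loops, the danger is that together they take a positive amount of time which is lost in the limit. We avoid counting them. Any lost time would be spent by a Brownian motion on the set $\gamma$. But the Brownian occupation measure has finite $\alpha$-energy for all $\alpha<2$, so it cannot charge $\gamma$, however the two are coupled.

\subsection{Related problems and literature}
\label{s12}
Loop-erased random walk was introduced by Lawler \cite{Lawler80}. Its relation to Brownian motion depends on the dimension $d$.
\begin{itemize}
\item
For $d \geq 4$, Brownian paths are simple by Dvoretzky et al.\ \cite{DEK}. The erased loops are microscopic, and the loop-erased walk itself scales to Brownian motion, see Lawler \cite[Chapter 7]{Lawlerbook}.
\item
For $d=2$, Lawler et al.\ \cite{LSW} identified the scaling limit as SLE$_2$. Lawler and Werner \cite{LW} introduced the Brownian loop soup, and Lawler and Trujillo Ferreras \cite{LTF} obtained it as a limit of random walk loop soups. Zhan \cite{Zhan} coupled SLE$_2$ with a Brownian motion of which it is a loop-erasure. Berestycki and Sauzedde \cite{BS} proved the planar analogue of Theorem \ref{main}.
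\item
For $d=3$, there is no counterpart of SLE, and $\gamma$ is defined as a lattice limit. The closest earlier result is the identity for ranges in \cite{SS}. We refer to Li and Shiraishi \cite{LS} and Hern\'andez-Torres et al.\ \cite{HLS} for the natural parametrization and the Minkowski content of $\gamma$.
\end{itemize}
Accounts of loop measures and loop-erasure for Markov chains can be found in Lawler and Limic \cite[Chapter 9]{LL} and Le Jan \cite{LeJan}.

Here is the plan of the proof.
\begin{itemize}
\item
Section \ref{s2} collects the facts that we need about loop measures, and contains the proof of Theorem \ref{main} $(1)$.
\item
Section \ref{s3} shows that the long loops converge, together with their positions and starting times.
\item
Section \ref{s4} shows that the short loops take little time, and completes the proofs of Theorem \ref{main} and Corollary \ref{cor}. It ends with some open problems.
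\end{itemize}
The letter $C$ stands for an absolute constant whose value may change from line to line.

\section{Basic properties of the loop measures}
\label{s2}
Recall that a Brownian bridge in $\mathbb{R}^3$ almost surely avoids any given point at all times strictly between its initial and final times. In particular,
\begin{equation}
\label{polar}
\mu(\{\ell;~x \in \ell\})=0 \quad \mbox{for each}~x \in \mathbb{R}^3.
\end{equation}
For a loop $\ell$, write $\widehat{\ell}(u):=\ell(uT(\ell))$, where $u$ runs over $[0,1)$, identified with the circle $\mathbb{R}/\mathbb{Z}$.

\begin{proposition}
\label{root}
Fix a simple curve $\gamma:[0,1] \to \mathbb{R}^3$. For $\mu$-almost every loop $\ell$ which meets $\gamma$, there is exactly one $u \in [0,1)$ with $\widehat{\ell}(u)=\gamma(\sigma(\ell))$. Furthermore, almost surely no two loops of $\mathcal{L}_\gamma$ have the same position.
\end{proposition}

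\begin{proof}
Let $\ell$ have distribution $\mathbb{Q}^t_x$. For a rational $v \in (0,1)$ such that $\widehat{\ell}([0,v])$ meets $\gamma$, let $Y_v$ be the first point of $\gamma$ which belongs to $\widehat{\ell}([0,v])$. Given the restriction of $\widehat{\ell}$ to $[0,v]$, the point $Y_v$ is fixed and the rest of the loop is a Brownian bridge. Hence, almost surely, $Y_v \notin \widehat{\ell}((v,1))$ for all such $v$.

Suppose that $\widehat{\ell}(u_1)=\widehat{\ell}(u_2)=\gamma(\sigma(\ell))$ with $0 \leq u_1<u_2<1$. Then $Y_v=\gamma(\sigma(\ell))=\widehat{\ell}(u_2)$ for any rational $v \in (u_1,u_2)$, which we have just excluded. This proves the first assertion.

If two loops $\ell \neq \ell'$ have the same position, then $\gamma(\sigma(\ell)) \in \ell'$. By the Mecke formula and \eqref{polar}, the expected number of such pairs in $\mathcal{L}$ is
\[
\int_{\{\ell \cap \gamma \neq \emptyset\}}\mu(\{\ell';~\gamma(\sigma(\ell)) \in \ell'\})\,\mu(d\ell)=0. \qedhere
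\]
\end{proof}

Since $\gamma$ and $\mathcal{L}$ are independent, Proposition \ref{root} implies Theorem \ref{main} $(1)$.

The {\em random walk loop measure} $\mu^n$ gives mass $k^{-1}6^{-k}$ to each nearest-neighbor path $\ell=(\ell_0,\ldots,\ell_k)$ in $U_n$ with $k \geq 2$ and $\ell_k=\ell_0$. Such a loop has an even number of steps, and we read its indices modulo $k$. We view it as an element of $\mathcal{C}$ with $T(\ell)=kh$. For $a>0$, let $\mu^n_a$ and $\mu_a$ be the restrictions of $\mu^n$ and $\mu$ to $\{T \geq a\}$. It is clear from \eqref{mu} that $\mu_a$ is a finite nonzero measure.

\begin{lemma}
\label{loops}
\leavevmode
\begin{enumerate}
\item
Let $k$ be even, and let $F$ be a set of paths with $k/2$ steps. For every index $i$,
\begin{equation}
\label{half}
\mu^n\big(T(\ell)=kh,~(\ell_i,\ldots,\ell_{i+k/2}) \in F\big) \leq C\delta^{-3}k^{-5/2}\max_{x \in U_n}\mathbb{P}_x\big((X_0,\ldots,X_{k/2}) \in F\big).
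\end{equation}
\item
For all $a,r>0$, we have $\mu^n(T(\ell)<a,~\diam\ell>r) \leq C\sqrt{a}\,r^{-4}$.
\item
For each $a>0$, the measure $\mu^n_a$ converges weakly to $\mu_a$ on $\mathcal{C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ The measure $\mu^n$ is invariant under cyclic shifts, so we may take $i=0$. The left side of \eqref{half} is then at most
\[
\frac1k\sum_{x \in U_n}\mathbb{P}_x\big((X_0,\ldots,X_{k/2}) \in F,~X_k=x\big).
\]
Apply the Markov property at step $k/2$, together with the bounds $\mathbb{P}_y(X_{k/2}=x) \leq Ck^{-3/2}$ and $\#U_n \leq C\delta^{-3}$.

$(2)$ If $\diam\ell>r$, then one of the two halves of $\ell$ has diameter larger than $r/2$, and so moves further than $r/4$ from its starting point. By Doob's inequality in $L^4$, the walk $X$ does this within $k/2$ steps with probability at most $C(k\delta^2)^2r^{-4}$. Thus, by \eqref{half}, the measure in question is at most
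\[
C\delta r^{-4}\sum_{1 \leq k<a/h}k^{-1/2} \leq C\sqrt{a}\,r^{-4}.
\]

$(3)$ This is standard, and stronger couplings are given in \cite{LTF,SS}. First replace the condition that the loop stay in $U$ by the condition that it start in $U$. By the local central limit theorem, the loops which start at a given vertex and have an even number $k$ of steps have total mass
\[
\frac{2}{k}\left(\frac{3}{2\pi k}\right)^{3/2}(1+o(1))=\frac{2h\,\delta^3}{t\,(2\pi t)^{3/2}}\,(1+o(1)), \qquad t=kh,
\]
uniformly in $t \geq a$. These are the terms of a Riemann sum for the integral in \eqref{mu} over $U \times [a,\infty)$. Since random walk bridges converge to Brownian bridges, the modified measures converge weakly.

It remains to restrict them to the open set $\{\max|\ell|<1\}$, whose boundary is contained in $\{\max|\ell|=1\}$. The measure \eqref{mu} without the indicator is $\sigma$-finite and invariant under Brownian scaling. So the disjoint sets $\{\max|\ell|=R\}$, $R>0$, all have the same measure, which must be $0$.
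\end{proof}

Let $\mathcal{L}^n$ be a Poisson point process with intensity $\mu^n$, independent of $\gamma^n$, and let $x_0,\ldots,x_m$ be the successive vertices of $\gamma^n$. Say that a loop $\ell$ is {\em attached at} $x_j$ if it visits $x_j$ and none of $x_0,\ldots,x_{j-1}$. In that case, let $\ell^{\circ}$ be the cyclic shift of $\ell$ which starts at a uniformly chosen visit to $x_j$. We include the short proof of the next result, since it fixes the intensity of the soup.

\begin{proposition}
\label{discrete}
\cite{LL,LW}
For each $j<m$, concatenate in uniform random order the shifts $\ell^{\circ}$ of the loops of $\mathcal{L}^n$ attached at $x_j$, and insert the result into $\gamma^n$ at $x_j$. The path so obtained is distributed as $S^n$, and its loop-erasure is $\gamma^n$.
\end{proposition}

\begin{proof}
The stopped paths with loop-erasure $(x_0,\ldots,x_m)$ correspond bijectively to the sequences $(\omega_j)_{j<m}$, where $\omega_j$ is a possibly trivial loop from $x_j$ in $U_n \setminus \{x_0,\ldots,x_{j-1}\}$. Write $|\omega|$ for the number of steps of $\omega$. Given the loop-erasure of the walk, the loops $\omega_j$ are therefore independent, and $\omega_j=\omega$ with probability proportional to $6^{-|\omega|}$.

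On the other hand, the shifted loops attached at the different vertices form independent Poisson processes. The one at $x_j$ has intensity $6^{-|\omega|}/N(\omega)$, where $N(\omega)$ is the number of returns of $\omega$ to $x_j$. If $\Lambda_j$ is its total intensity, then the concatenation equals $\omega$ with probability
\[
e^{-\Lambda_j}\,6^{-|\omega|}\sum_{p \geq 0}\frac{1}{p!}\sum_{\substack{N_1+\cdots+N_p=N(\omega)\\ N_1,\ldots,N_p \geq 1}}\frac{1}{N_1 \cdots N_p}.
\]
The double sum is the coefficient of $z^{N(\omega)}$ in $\exp(-\log(1-z))$, which is $1$.
\end{proof}

For the remainder of the paper, we use Theorem \ref{known} $(1)$ and Skorokhod's representation to define all the curves $\gamma^n$ and $\gamma$ on one probability space, and to parametrize them injectively by $[0,1]$ so that
\begin{equation}
\label{unif}
\|\gamma^n-\gamma\|_{\infty} \longrightarrow 0 \quad \mbox{a.s.}
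\end{equation}
The loop soups are independent of these curves, and $S^n$ is the path built in Proposition \ref{discrete}. For a lattice loop $\ell$ attached at $x_j$, define its position $\sigma^n(\ell)$ by $\gamma^n(\sigma^n(\ell))=x_j$.

\section{The long loops}
\label{s3}
In this section we study the attached loops of duration at least $a$. Subsection \ref{s31} deals with the times at which a single loop meets the curve. In Subsection \ref{s32} we deduce the convergence of all the long loops, with their positions.

\subsection{The contact times}
\label{s31}
Fix $a>0$. By Lemma \ref{loops} $(3)$, there are random loops $\ell^n$ and $\ell$, whose distributions are $\mu^n_a$ and $\mu_a$ normalized to have mass $1$, such that $\rho(\ell^n,\ell) \to 0$ almost surely. Take them independent of $\gamma$ and of the curves $\gamma^n$. Define the sets of {\em contact times}
\[
Z:=\{u \in \mathbb{R}/\mathbb{Z};~\widehat{\ell}(u) \in \gamma\}
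\quad \mbox{and} \quad
Z^n:=\{u \in \mathbb{R}/\mathbb{Z};~\widehat{\ell^n}(u)~\mbox{is a vertex of}~\gamma^n\}.
\]
Let $D_n:=\sup_{u \in Z}\dist(u,Z^n)$, with the conventions $\sup\emptyset=0$ and $\dist(u,\emptyset)=1$.

\begin{proposition}
\label{contact}
$D_n \to 0$ in probability.
\end{proposition}

\begin{proof}
Fix an integer $M \geq 4$ and $0<\epsilon<1$, and let $n$ be so large that $a/h \geq M$. Consider a lattice loop with $k \geq a/h$ steps, and put $b:=\lfloor k/M \rfloor$, so that $k/(2M) \leq b \leq k/4$. Its indices are covered by at most $2M$ blocks of the form $[ib,(i+1)b)$. Call such a block {\em bad} if both of the following hold:
\begin{itemize}
\item
at some index in the block, the loop is at a vertex of $U_n$ within distance $\epsilon^2$ of $\gamma^n$;
\item
the loop does not visit $\gamma^n$ at any index in $[ib,(i+2)b]$.
\end{itemize}
This condition involves only $2b \leq k/2$ consecutive steps.

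Condition on $\gamma^n$, and consider the same event for the walk $X$ and the block $[0,b)$. Stop $X$ at the first index at which it is in $U_n$ and within distance $\epsilon^2$ of $\gamma^n$. If the block is bad, then from this index on, either $X$ travels a distance $\sqrt{\epsilon}$ before visiting $\gamma^n$, or it needs more than $b$ steps to travel that distance. By the strong Markov property, the first alternative has probability at most $q_n(\epsilon)$. Since $|X_j-X_0|^2-j\delta^2$ is a martingale, the mean number of steps needed to travel a distance $\sqrt{\epsilon}$ is at most $(\sqrt{\epsilon}+\delta)^2/\delta^2$. So the second alternative has probability at most
\[
\frac{(\sqrt{\epsilon}+\delta)^2}{b\,\delta^2} \leq \frac{M(\sqrt{\epsilon}+\delta)^2}{a}.
\]
Now apply \eqref{half} to each block, and note that $\delta^{-3}\sum_{k \geq a/h}k^{-5/2} \leq Ca^{-3/2}$. We get
\[
\mu^n_a(\mbox{some block is bad}) \leq CMa^{-3/2}\left(q_n(\epsilon)+\frac{M(\sqrt{\epsilon}+\delta)^2}{a}\right).
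\]
The total mass of $\mu^n_a$ has a positive limit. Taking expectations and using \eqref{hit}, we find that
\begin{equation}
\label{nobad}
\lim_{\epsilon \to 0}\limsup_{n \to \infty}\mathbb{P}(\ell^n~\mbox{has a bad block})=0.
\end{equation}

Suppose that $\ell^n$ has $k$ steps and no bad block, and that
\begin{equation}
\label{close}
\|\widehat{\ell^n}-\widehat{\ell}\|_{\infty}+\|\gamma^n-\gamma\|_{\infty}+2\delta \leq \epsilon^2.
\end{equation}
Let $u \in Z$. The vertex of $\ell^n$ with index $\lfloor uk \rfloor$ is then within distance $\epsilon^2$ of $\gamma^n$. As its block is not bad, $\ell^n$ visits $\gamma^n$ at an index which differs from $\lfloor uk \rfloor$ by at most $2b$. Hence $\dist(u,Z^n) \leq (2b+1)/k \leq 3/M$, and so $D_n \leq 3/M$.

For fixed $\epsilon$, the probability of \eqref{close} tends to $1$. Therefore, \eqref{nobad} gives $\mathbb{P}(D_n>3/M) \to 0$ for every $M \geq 4$.
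\end{proof}

\subsection{Positions and starting times}
\label{s32}
We record the attached loops of duration at least $a$ in the finite point configurations
\begin{align*}
\Pi_a&:=\{(\sigma(\ell),\ell^{\circ});~\ell \in \mathcal{L}_\gamma,~T(\ell) \geq a\},\\
\Pi^n_a&:=\{(\sigma^n(\ell),\ell^{\circ});~\ell \in \mathcal{L}^n~\mbox{is attached to}~\gamma^n,~T(\ell) \geq a\}.
\end{align*}
These are regarded as counting measures on $[0,1] \times \mathcal{C}$, with the weak topology. Thus, a sequence of configurations converges if the number of points is eventually that of the limit, and the points can be labeled so that each of them converges.

\begin{proposition}
\label{long}
As $n \to \infty$, the family $(\gamma^n,(\Pi^n_{1/j})_{j \geq 1})$ converges in distribution to $(\gamma,(\Pi_{1/j})_{j \geq 1})$ for the product topology.
\end{proposition}

\begin{proof}
Fix $a>0$, and let $\ell^n$ and $\ell$ be as in Subsection \ref{s31}. On the event $\{Z=\emptyset\}$, the compact sets $\ell$ and $\gamma$ are disjoint, so $\ell^n$ is not attached to $\gamma^n$ for large $n$. We claim that on the event $\{Z \neq \emptyset\}$, the loop $\ell^n$ is attached outside an event of vanishing probability, and
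\begin{equation}
\label{single}
(\sigma^n(\ell^n),(\ell^n)^{\circ}) \longrightarrow (\sigma(\ell),\ell^{\circ}) \quad \mbox{in probability}.
\end{equation}
By Proposition \ref{contact}, it is enough to prove almost sure convergence along any subsequence for which $D_n \to 0$ almost surely.

Let $u^*$ be the unique time with $\widehat{\ell}(u^*)=\gamma(\sigma(\ell))$, given by Proposition \ref{root}. Since $D_n \to 0$, for large $n$ there are $u_n \in Z^n$ with $u_n \to u^*$. In particular, $\ell^n$ is attached. Write $\widehat{\ell^n}(u_n)=\gamma^n(s_n)$. By \eqref{unif}, every limit point $s$ of $(s_n)$ satisfies $\gamma(s)=\gamma(\sigma(\ell))$. As $\gamma$ is simple, $s_n \to \sigma(\ell)$. But $\sigma^n(\ell^n) \leq s_n$, and so
\begin{equation}
\label{upper}
\limsup_{n \to \infty}\sigma^n(\ell^n) \leq \sigma(\ell).
\end{equation}
Next, let $v_n \in \mathbb{R}/\mathbb{Z}$ be the time at which $(\ell^n)^{\circ}$ starts, and let $(v,s)$ be any limit point of $(v_n,\sigma^n(\ell^n))$. Then $\widehat{\ell}(v)=\gamma(s)$, which forces $s \geq \sigma(\ell)$. By \eqref{upper} we have $s=\sigma(\ell)$, and hence $v=u^*$. Thus $\sigma^n(\ell^n) \to \sigma(\ell)$ and $v_n \to u^*$. The cyclic shift of a loop is jointly continuous in the loop and the starting time, so \eqref{single} follows.

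Now build the restrictions of $\mathcal{L}^n$ and $\mathcal{L}$ to $\{T \geq a\}$ from independent copies of the family $((\ell^n)_{n \geq 1},\ell)$. The numbers of copies used are Poisson variables with converging means, and we may couple them to be equal with probability tending to $1$. Applying the above to each copy, we see that $(\gamma^n,\Pi^n_a)$ converges in distribution to $(\gamma,\Pi_a)$.

For $a'>a$, the configurations $\Pi^n_{a'}$ and $\Pi_{a'}$ are the restrictions of $\Pi^n_a$ and $\Pi_a$ to $\{T \geq a'\}$, and almost surely no loop of $\mathcal{L}$ has duration exactly $a'$. So the convergence holds jointly for any finite set of values of $a$.
\end{proof}

\section{The short loops and the limiting path}
\label{s4}
In Subsection \ref{s41}, we bound the time that $S^n$ spends outside its long loops. In Subsection \ref{s42}, we combine this bound with Proposition \ref{long} to identify the limit of $S^n$. Subsection \ref{s43} contains some questions suggested by the result.

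\subsection{The energy argument}
\label{s41}
Define the truncated clocks
\[
A^n_a(s):=\sum_{(\sigma,\omega) \in \Pi^n_a,~\sigma \leq s}T(\omega)
\quad \mbox{and} \quad
A_a(s):=\sum_{(\sigma,\omega) \in \Pi_a,~\sigma \leq s}T(\omega),
\]
so that $A_a(s) \uparrow A(s)$ as $a \downarrow 0$. Let
\[
R^n_a:=T(S^n)-A^n_a(1)
\]
be the time that $S^n$ uses for the steps of $\gamma^n$ and for the attached loops of duration less than $a$.

\begin{lemma}
\label{energy}
Let $B$ be a standard Brownian motion stopped on $\partial U$, and let $\gamma'$ have the same distribution as $\gamma$. For any coupling of $B$ and $\gamma'$,
\[
\Leb\{t \leq T(B);~B(t) \in \gamma'\}=0 \quad \mbox{a.s.}
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the occupation measure of $B$, and extend $B$ to a Brownian motion on $[0,\infty)$. Take $\alpha=\frac74$. For each $L<\infty$,
\[
\mathbb{E}\int_0^L\int_0^L\frac{ds\,dt}{|B(t)-B(s)|^{\alpha}}=\mathbb{E}|B(1)|^{-\alpha}\int_0^L\int_0^L\frac{ds\,dt}{|t-s|^{\alpha/2}}<\infty.
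\]
So $\nu$ has finite $\alpha$-energy almost surely. If $\nu(\gamma')>0$, then the restriction of $\nu$ to $\gamma'$ is a nonzero measure of finite $\alpha$-energy. Frostman's energy method, see M\"orters and Peres \cite[Theorem 4.27]{MP}, then gives $\dim_H\gamma' \geq \frac74$. By Theorem \ref{known} $(3)$, this has probability $0$.
\end{proof}

\begin{proposition}
\label{short}
For every $\epsilon>0$,
\[
\lim_{a \to 0}\limsup_{n \to \infty}\mathbb{P}(R^n_a>\epsilon)=0.
\]
\end{proposition}

\begin{proof}
For $r>0$, put $L_n(r):=\Leb\{t \leq T(S^n);~\dist(S^n(t),\gamma^n) \leq r\}$. If every loop of $\mathcal{L}^n$ with duration less than $a$ has diameter at most $r$, then $S^n$ is within distance $r$ of $\gamma^n$ at all the times counted by $R^n_a$. Hence, by Lemma \ref{loops} $(2)$,
\[
\mathbb{P}(R^n_a>\epsilon) \leq C\sqrt{a}\,r^{-4}+\mathbb{P}(L_n(r)>\epsilon).
\]
It remains to check that $\limsup_{n}\mathbb{P}(L_n(r)>\epsilon) \to 0$ as $r \to 0$.

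If this fails, then there are $r_j \to 0$ and $n_j \to \infty$ such that $\mathbb{P}(L_{n_j}(r_j)>\epsilon)$ stays bounded away from $0$. The pairs $(S^{n_j},\gamma^{n_j})$ are tight, because each coordinate converges in distribution. After passing to a subsequence and using Skorokhod's representation, they converge almost surely to a pair $(B,\gamma')$ as in Lemma \ref{energy}. If $t<T(B)$ and $B(t) \notin \gamma'$, then $\dist(S^{n_j}(t),\gamma^{n_j})>r_j$ for large $j$. Since also $T(S^{n_j}) \to T(B)$, bounded convergence and Lemma \ref{energy} show that $L_{n_j}(r_j) \to 0$ almost surely, a contradiction.
\end{proof}

\subsection{Identification of the limit}
\label{s42}

\begin{proof}[Proof of Theorem \ref{main} $(2)(3)(4)$]
Throughout the proof, $a$ ranges over $\{1,\frac12,\frac13,\ldots\}$. The construction in Proposition \ref{discrete} has the following two properties.
\begin{enumerate}
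\item[(i)]
For each $s \in [0,1]$, the last time $t^n(s)$ at which $S^n$ is at the point $\gamma^n(s)$ satisfies
\[
A^n_a(s) \leq t^n(s) \leq A^n_a(s)+R^n_a.
\]
\item[(ii)]
For each $(\sigma,\omega) \in \Pi^n_a$, there is a time $t$ such that $S^n(t+\cdot)=\omega$ on $[0,T(\omega)]$, and
\[
A^n_a(\sigma-) \leq t \leq A^n_a(\sigma)-T(\omega)+R^n_a.
\]
\end{enumerate}
Indeed, the attached loops completed by time $t^n(s)$ are exactly those with position at most $s$. Likewise, $\omega$ is traversed after the loops with smaller positions and before those with larger positions. In both cases, the time not accounted for by long loops is at most $R^n_a$.

By Donsker's theorem and Proposition \ref{long}, the triples $(S^n,\gamma^n,(\Pi^n_a)_a)$ are tight. Let $(B,\gamma,(\Pi_a)_a)$ be the limit in distribution along a subsequence. Then $B$ is a standard Brownian motion stopped on $\partial U$, and $(\gamma,(\Pi_a)_a)$ has the distribution described in Section \ref{s3}. Note that the clock $A$ and the prescription \eqref{W} are determined by $(\gamma,(\Pi_a)_a)$. By Skorokhod's representation, we may assume that the convergence is almost sure. Properties (i) and (ii) concern only the triple, so they remain valid. We show in three steps that $B=W$.

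\medskip\noindent
{\bf Step 1: the total duration.} For each $a$, we have $R^n_a \to R_a:=T(B)-A_a(1) \geq 0$. The variables $R_a$ decrease as $a \downarrow 0$, and $\mathbb{P}(R_a>\epsilon) \leq \liminf_n\mathbb{P}(R^n_a>\epsilon)$. By Proposition \ref{short},
\begin{equation}
\label{total}
R_a \downarrow 0 \quad \mbox{and} \quad A(1)=T(B)<\infty \quad \mbox{a.s.}
\end{equation}

\medskip\noindent
{\bf Step 2: the curve.} Suppose that $s$ is not one of the countably many positions. Then $A^n_a(s) \to A_a(s)$ for every $a$. By (i), all limit points of $t^n(s)$ lie in $[A_a(s),A_a(s)+R_a]$. Letting $a \downarrow 0$, we get $t^n(s) \to A(s)$. Since $S^n(t^n(s))=\gamma^n(s)$, it follows that
\begin{equation}
\label{oncurve}
B(A(s))=\gamma(s).
\end{equation}
The clock is right-continuous, so \eqref{oncurve} extends to all $s \in [0,1)$. It also holds for $s=1$, by \eqref{total} and the fact that $S^n$ and $\gamma^n$ end at the same point. As $\gamma$ is injective, \eqref{oncurve} shows that $A$ is injective, hence strictly increasing. This proves $(2)$.

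\medskip\noindent
{\bf Step 3: the loops.} Let $(\sigma,\omega)$ be a point of $\Pi_a$, and let $(\sigma^n,\omega^n) \in \Pi^n_a$ converge to it. By Theorem \ref{main} $(1)$, no other point of $\Pi_a$ has position $\sigma$. Consequently, both $A^n_a(\sigma^n-)$ and $A^n_a(\sigma^n)-T(\omega^n)$ converge to $A_a(\sigma-)$. Taking a limit point of the times given by (ii), we obtain
\[
t_a \in [A_a(\sigma-),A_a(\sigma-)+R_a] \quad \mbox{such that} \quad B(t_a+\cdot)=\omega~\mbox{on}~[0,T(\omega)].
\]
The same point $(\sigma,\omega)$ belongs to $\Pi_a$ for all smaller values of $a$, and $t_a \to A(\sigma-)$ as $a \downarrow 0$ by \eqref{total}. By the continuity of $B$,
\begin{equation}
\label{onloop}
B(A(\sigma-)+t)=\omega(t) \quad \mbox{for}~0 \leq t \leq T(\omega).
\end{equation}

\medskip
Comparing \eqref{total}, \eqref{oncurve} and \eqref{onloop} with \eqref{W}, we conclude that $B=W$ almost surely. This proves $(3)$. It also shows that every subsequential limit of $(S^n,\gamma^n)$ is distributed as $(W,\gamma)$, which proves $(4)$.
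\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
$(1)$ We have $W(A(s))=\gamma(s)$. At any later time, $W$ is either at a point $\gamma(s')$ with $s'>s$, or on a loop with position larger than $s$. In neither case is it in $\gamma([0,s])$.

$(2)$ The set $E$ consists of the times $A(s-)$ and $A(s)$ for $0 \leq s \leq 1$, so $W(E)=\gamma$. By Kaufman's theorem \cite{Kaufman}, see also \cite[Chapter 9]{MP}, almost surely a Brownian motion in dimension at least $2$ doubles the Hausdorff dimension of all sets of times simultaneously. Hence $2\dim_HE=\dim_H\gamma=\beta$.

$(3)$ The lengths of the time intervals of the loops add up to $A(1)$, so $\Leb E=0$. Thus, the occupation measure of $W$ is the sum of those of the loops. In particular, $A(1)$ is distributed as the exit time of Brownian motion from $U$, whose Laplace transform is the right side of \eqref{laplace}, see Ciesielski and Taylor \cite{CT}. The left side equals $\mathbb{E}e^{-\lambda A(1)}$, by the exponential formula for the Poisson process $\mathcal{L}$ given $\gamma$.
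\end{proof}

\subsection{Further open problems}
\label{s43}
Proposition \ref{short} gives no rate, and says little about the durations of the short loops. These durations are the lengths of the gaps of the set $E$ in Corollary \ref{cor}. For the zero set of linear Brownian motion, counting short gaps recovers the local time. We expect that here it recovers the Minkowski content of $\gamma$ constructed in \cite{HLS}.

\begin{conj}
There is a constant $c>0$ such that almost surely, for every $s \in [0,1]$, the quantity
\[
a^{\beta/2}\,\#\{\ell \in \mathcal{L}_\gamma;~\sigma(\ell) \leq s,~T(\ell) \geq a\}
\]
converges as $a \to 0$ to $c$ times the $\beta$-dimensional Minkowski content of $\gamma([0,s])$.
\end{conj}

The path $W$ also meets $\gamma$ at times outside $E$, since a loop may touch $\gamma$ beyond its position. Conditionally on $\gamma$, the clock $A$ has independent increments, which may help with the following questions.

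\begin{op}
\leavevmode
\begin{enumerate}
\item
Is there a gauge function for which the Hausdorff measure of $E$ is almost surely positive and finite?
\item
If so, does the same gauge function work for the larger set $\{t;~W(t) \in \gamma\}$?
\end{enumerate}
\end{op}

\end{document}
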